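\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1 \right\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Sharp $L_1-L_q$ Khinchin inequalities for sums of random signs, $1<q<\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the best constant in the classical Khinchin inequality between the first and the $q$-th moment, for every $q>1$. It is attained by a sum of two signs for $q\leq4$, it is Gaussian for $q\geq5$, and the extremiser changes infinitely many times in between. For $q\geq 5$ we also find the best $L_p-L_q$ constant for all $1\leq p\leq2$.
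\end{abstract}

\maketitle

\section{Introduction and results}

Let $\e_1,\e_2,\dots$ be independent symmetric random signs. For $0<p<q$, denote by $C_{p,q}$ the smallest constant for which Khinchin's inequality \cite{K},
\[
\|S\|_q\leq C_{p,q}\|S\|_p,
\]
holds for all finite sums $S=\sum a_j\e_j$ with real coefficients. We write $S_n=\e_1+\dots+\e_n$ and $\gamma_p=\|Z\|_p$, where $Z$ is a standard Gaussian random variable. Taking $S_2$, or $S_n$ with $n\to\infty$, shows that
\begin{equation}\label{eq:two}
C_{p,q}\geq\max\left\{2^{1/p-1/q},\ \gamma_q/\gamma_p\right\}.
\end{equation}

Finding $C_{p,q}$ is a long-standing problem. Szarek \cite{S} proved that $C_{1,2}=\sqrt2$, and Haagerup \cite{H} settled all the cases where one exponent equals $2$ (see also \cite{NP}). His theorem also determines $C_{p,q}$ when $p\leq p_0$, $q\leq2$ and when $p_0\leq p\leq2\leq q$, where $p_0=1.847..$. Nayar and Oleszkiewicz \cite{NO} treated even exponents, and Bara\'nski, Murawski, Nayar and Oleszkiewicz \cite{BMNO} found $C_{4,q}$ (see \cite{GQ} for related recent work). In each of these cases \eqref{eq:two} is an equality. We know of no published determination of $C_{p,q}$ with $p<p_0$ and $q>2$. There the extremisers for $C_{p,2}$ and $C_{2,q}$ differ, and the available bound $C_{p,2}C_{2,q}$ is wasteful. Here we solve the problem for $p=1$ and all $q$.

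\subsection{The first moment}
Our main theorem says that it is enough to test sums of an even number of signs with equal weights.

\begin{theorem}\label{thm:main}
For every $q>1$,
\begin{equation}\label{eq:main}
C_{1,q}=\sup_{n=2,4,6,\dots}\frac{\|S_n\|_q}{\|S_n\|_1}.
\end{equation}
Moreover,

(a) for $1<q\leq4$, we have $C_{1,q}=2^{1-1/q}$,

(b) for $4<q<5$, we have $C_{1,q}>\gamma_q/\gamma_1$, the supremum is attained, and the smallest $n$ attaining it tends to infinity as $q\to5^-$,

(c) for $q\geq5$, we have $C_{1,q}=\gamma_q/\gamma_1$.
\end{theorem}

In particular, \eqref{eq:two} is not always an equality, and there are infinitely many phase transitions, accumulating at $q=5$. For example, at $q=4.2$ the ratios for $S_2$, $S_4$ and $Z$ are $1.695..$, $1.703..$ and $1.684..$, respectively.

Since $s\mapsto\log\|S\|_{1/s}$ is convex, the equality $C_{1,4}=2^{3/4}$ has the following consequence, which contains (a).

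\begin{corollary}
For $0<p\leq1$ and $p<q\leq4$, we have $C_{p,q}=2^{1/p-1/q}$.
\end{corollary}

\subsection{Gaussian constants}
Part (c) extends to larger $p$.

\begin{theorem}\label{thm:gauss}
For $1\leq p\leq2$ and $q\geq5$, we have $C_{p,q}=\gamma_q/\gamma_p$.
\end{theorem}

By Theorem \ref{thm:main}, the threshold $5$ cannot be lowered. Neither can the threshold $1$, as we explain at the end of the paper.

\subsection{Organisation of the paper}
Section \ref{sec:proof} describes the strategy and deduces Theorem \ref{thm:main} from two integral inequalities, a local statement and Theorem \ref{thm:gauss}. Section \ref{sec:lemmas} collects one-variable estimates. The integral inequalities are proved in Section \ref{sec:int}, the local statement in Section \ref{sec:local}, and Theorem \ref{thm:gauss} in Section \ref{sec:gauss}.

\section{Proof of the main result}\label{sec:proof}

\subsection{Overview}
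Our starting point is the scheme which Chasapis, Gurushankar and Tkocz \cite{CGT} applied to uniform random variables, and which goes back to Haagerup \cite{H} and to Nazarov and Podkorytov \cite{NP}. A moment is written as an integral of the characteristic function, the AM--GM inequality with weights $a_j^2$ separates the summands, and large coefficients are handled by other means.

On its own, this scheme cannot give \eqref{eq:main}, because it compares $S$ with a ``sum of $s$ signs'' where $s$ is any real number. For $q=4$, for instance, it gives a bound larger than $2^{3/4}$ when $s$ is slightly above $2$. To recover integrality, we split the Fourier integral in two and rescale the factors on its tail before applying AM--GM. This improves Haagerup's bound by an amount which is large enough unless the vector of coefficients is close to a multiple of $(1,\dots,1,0,0,\dots)$. Near such a vector we argue directly. If the number $n$ of ones is even, the atom of $S_n$ at $0$ makes $\|S\|_1$ grow linearly with the perturbation, while $\|S\|_q$ grows at most quadratically. If $n$ is odd, the ratio does not exceed the Gaussian one.

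\begin{remark}
Stability estimates for Szarek's inequality, such as those in \cite{DDS,X}, measure the distance from $S_2$. We need stability at every $S_n$ at once, with errors of order $n^{-2}$.
\end{remark}

Besides Szarek's inequality, we use the following result of Eaton \cite{E} (see also \cite{Ko}):
\begin{equation}\label{eq:eaton}
(x_j)\mapsto\E\Big|\sum\sqrt{x_j}\,\e_j\Big|^q\quad\text{is Schur-concave for }q\geq3.
\end{equation}

\subsection{Details}
Throughout, $a_1\geq a_2\geq\dots\geq0$, $x_j=a_j^2$ and $\sum x_j=1$. For a function $F$ of the variable $x$, put $\av{F}=\sum_{j:\,x_j>0}x_jF(x_j)$. Let
\[
m_p=\frac{\|S\|_p}{\gamma_p},\qquad \kappa=\av{x}=\sum a_j^4,\qquad v=\av{(x-\kappa)^2}=\av{x^2}-\kappa^2.
\]
Since $x_j\leq\sqrt\kappa$, we have $x_j-\kappa\leq\frac14$ and $v\leq\kappa^{3/2}-\kappa^2\leq\kappa/4$. The distance from equal weights is measured by
\[
d^2=\sum_j\delta(x_j/\kappa)^2,\qquad \delta(y)=\min\{\sqrt y,\ |\sqrt y-1|,\ 1\}.
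\]
Let $\phi(t)=\prod\cos(a_jt)$, $g(t)=e^{-t^2/2}$ and $f_x(t)=|\cos(t\sqrt x)|^{1/x}$, $t>0$. We write $f_x=f_x^0+f_x^1$, where $f_x^0$ is the restriction of $f_x$ to $\{t\sqrt x\leq\pi/2\}$. Then $f_x^0\leq g$, and $|\phi|\leq\av{f_x}$ by AM--GM.

\begin{lemma}\label{lm:fourier}
For $0<p<2$ and $J_p=\int_0^\infty(1-g)t^{-p-1}\dd t=2^{-p/2}\Gamma(1-\frac p2)/p$, we have
\begin{equation}\label{eq:Fp}
m_p^p=\frac1{J_p}\int_0^\infty\frac{1-\phi}{t^{p+1}}\dd t=1+\frac1{J_p}\int_0^\infty\frac{g-\phi}{t^{p+1}}\dd t.
\end{equation}
For $4<q<6$ and $I_q=\int_0^\infty t^{5-q}g\dd t=2^{2-q/2}\Gamma(3-\frac q2)$, we have
\begin{equation}\label{eq:Fq}
m_q^q=1-\frac{q(q-2)}{12}\kappa+\frac{q(q-2)(q-4)}{I_q}\int_0^\infty\frac{(1-\kappa t^4/12)g-\phi}{t^{q+1}}\dd t.
\end{equation}
\end{lemma}
\begin{proof}
By scaling, $|s|^p$ is a constant multiple of $\int_0^\infty(1-\cos st)t^{-p-1}\dd t$, and $|s|^q$ is a constant multiple of $\int_0^\infty(1-\frac{s^2t^2}2+\frac{s^4t^4}{24}-\cos st)t^{-q-1}\dd t$. Put $s=S$ and $s=Z$, take expectations and divide. For \eqref{eq:Fq}, use $\E S^4=3-2\kappa$ and the identities
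\[
\int_0^\infty\frac{1-t^2/2+t^4/8-g}{t^{q+1}}\dd t=\frac{I_q}{q(q-2)(q-4)},\qquad\int_0^\infty\frac{1-g}{t^{q-3}}\dd t=\frac{I_q}{q-4},
\]
which follow by integration by parts.
\end{proof}

As $J_1=1/\gamma_1$, we get, with $\phi_+=\max\{\phi,0\}$,
\begin{equation}\label{eq:N}
m_1\geq N:=\gamma_1\int_0^\infty\frac{1-\phi_+}{t^2}\dd t\geq\av{H},
\end{equation}
where, as computed by Haagerup \cite{H},
\[
H(x)=\gamma_1\int_0^\infty\frac{1-f_x}{t^2}\dd t=\sqrt{2x}\,\frac{\Gamma(\frac1{2x}+\frac12)}{\Gamma(\frac1{2x})}.
\]
For even $n$ we have $\E|S_n|=\E|S_{n-1}|=n\,\mathbb P(S_n=0)$. Hence
\begin{equation}\label{eq:flat}
\frac{\E|S_n|}{\gamma_1\sqrt n}=\begin{cases}H(1/n),&n\text{ even},\\ 1/H(1/n),&n\text{ odd}.\end{cases}
\end{equation}

The first ingredient is the improvement of \eqref{eq:N} announced above.

\begin{theorem}\label{thm:lower}
If $\kappa\leq0.3$, then
\[
N\geq H(\kappa)+\frac2{15}v+\Big(\frac{d^2}9-\frac1{300}\Big)\kappa^2.
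\]
\end{theorem}

Let $K=K(q)$ be the right hand side of \eqref{eq:main} multiplied by $\gamma_1/\gamma_q$. By the central limit theorem $K\geq1$, and \eqref{eq:main} is the assertion that $m_q\leq Km_1$.

\begin{theorem}\label{thm:upper}
Let $4\leq q\leq5$. If $\kappa\leq0.3$ and $d^2\geq\frac34$, then
\[
m_q\leq K\Big(H(\kappa)+\frac2{15}v+\frac2{25}\kappa^2\Big).
\]
\end{theorem}

\begin{theorem}\label{thm:local}
Let $4\leq q\leq5$. If $\kappa>0.3$ or $d^2\leq\frac34$, then $m_q\leq Km_1$.
\end{theorem}

Since $\frac1{12}-\frac1{300}=\frac2{25}$, these three theorems give \eqref{eq:main} for $4\leq q\leq5$. For $q\geq5$, both \eqref{eq:main} and (c) follow from Theorem \ref{thm:gauss}.

For even $n\geq4$ and $x=1/n$, the bound $H(x)\geq e^{-x/4}$ of Lemma \ref{lm:H} gives
\[
\frac{\|S_n\|_4^4}{\|S_n\|_1^4}\leq\frac{\pi^2}4(3-2x)e^x\leq\frac{5\pi^2}8e^{1/4}<8=\frac{\|S_2\|_4^4}{\|S_2\|_1^4}.
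\]
Thus $C_{1,4}=2^{3/4}$, and H\"older's inequality yields (a) and \eqref{eq:main} for $1<q\leq4$.

Now let $4<q<5$. By Lemmas \ref{lm:H} and \ref{lm:mq}(iii), the sum $S_n/\sqrt n$ with $n$ even satisfies
\[
\log\frac{m_q}{m_1}\geq\frac{5-q}{12n}-O(n^{-2}).
\]
The ratios in \eqref{eq:main} therefore exceed their limit $\gamma_q/\gamma_1$ for large $n$, so the supremum is attained. At $q=5$, Lemma \ref{lm:large-q} shows that $\log m_5<-\frac1{4n}\leq\log m_1$ for each even $n$. By continuity in $q$, no fixed $n$ is a maximiser once $q$ is close enough to $5$. This proves (b).\hfill$\square$

\section{Auxiliary lemmas}\label{sec:lemmas}

\subsection{A lemma concerning the gamma function}

\begin{lemma}\label{lm:H}
On $(0,1]$, the function $\ell=\log H$ satisfies
\[
-\frac14\leq\ell'\leq-\frac14+\frac{x^2}8,\qquad0\leq\ell''\leq\frac x4,\qquad\max\Big\{0,\frac{x^3}{24}-\frac{x^5}{20}\Big\}\leq\ell+\frac x4\leq\frac{x^3}{24}.
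\]
Moreover,
\begin{equation}\label{eq:conv}
\av H\geq H(\kappa)\Big(1+\frac{47}{96}\Big(\frac14-\frac{\kappa^2}8\Big)^2v\Big).
\end{equation}
\end{lemma}
\begin{proof}
Gauss's integral for the digamma function gives
\[
\frac{\mathrm d}{\mathrm ds}\log\frac{\Gamma(s+1/2)}{\sqrt s\,\Gamma(s)}=\frac12\int_0^\infty e^{-st}\tanh(t/4)\dd t.
\]
Integrating from $s=\frac1{2x}$ to $\infty$, we obtain
\[
\ell(x)=-\int_0^\infty e^{-u}\frac{\tanh(xu/2)}{2u}\dd u.
\]
The bounds follow by differentiating under the integral sign and using, for $w\geq0$,
\[
1-w^2\leq\tanh'w\leq1,\qquad -2w\leq\tanh''w\leq0,\qquad\tanh w\leq w-\tfrac13w^3+\tfrac2{15}w^5.
\]
Next put $w=\ell'(\kappa)(x_j-\kappa)\geq-\frac1{16}$. By the convexity of $\ell$,
\[
H(x_j)/H(\kappa)\geq e^w\geq1+w+\tfrac12w^2+\tfrac16w^3\geq1+w+\tfrac{47}{96}w^2.
\]
Averaging gives \eqref{eq:conv}.
\end{proof}

\subsection{Lemmas concerning powers of the cosine}

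\begin{lemma}\label{lm:L}
Let $L(x)=3\gamma_1\int_0^\infty f_x^1(t)t^{-2}\dd t$, $0<x\leq1$. Then $L(x)e^{x/4}/x$ is nondecreasing and at least $1$, and $L(x)\leq x(1+x/3)$.
\end{lemma}
\begin{proof}
Since $\sum_{i\in\mathbb Z}(u+i\pi)^{-2}=\sin^{-2}u$, we have
\[
L(x)=\gamma_1\sqrt x\int_0^{\pi/2}k(u)\cos^{1/x}u\dd u,\qquad k(u)=\frac3{\sin^2u}-\frac3{u^2}.
\]
The function $k$ is a power series in $u^2$ with positive coefficients, $k(0)=1$ and $k(\frac\pi2)<1+\frac{\pi^2}{12}$. So $k$ is increasing and $1\leq k(u)\leq1+u^2/3$. With $\cos u\leq e^{-u^2/2}$, this gives the upper bound.

By the beta integral, $\gamma_1\sqrt x\int_0^{\pi/2}\cos^{1/x}u\dd u=xH(x)$. Thus $L(x)/(xH(x))$ is the mean of $k$ under the density proportional to $\cos^{1/x}u$. These densities have monotone likelihood ratios, so the mean increases with $x$, and it is at least $1$. By Lemma \ref{lm:H}, the same two properties hold for $H(x)e^{x/4}$.
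\end{proof}

\begin{lemma}\label{lm:tail}
For $q=4+r$, $0<r\leq1$ and $0<x\leq\sqrt{0.3}$, we have
\[
\frac1{I_q}\int_0^\infty\frac{f_x^1(t)}{t^{q+1}}\dd t\leq0.013\,e^{-4r/3}x^2.
\]
\end{lemma}
\begin{proof}
Let $\mu(w)=\min\{w,1\}$. As $1/x>9/5$, we have $|\cos(\frac\pi2+w)|^{1/x}\leq\mu^{9/5}\leq\frac15\mu+\frac45\mu^2$ for $w\geq0$. The integral in the statement is therefore at most $x^{q/2}A_q$, where
\[
A_q=\int_0^\infty\frac{\frac15\mu+\frac45\mu^2}{(w+\pi/2)^{q+1}}\dd w=\frac1{5q}\int_0^1\frac{1+8w}{(w+\pi/2)^q}\dd w.
\]
Direct integration gives $A_4=0.01240..$ and $A_5=0.00489..$, so $A_q\leq0.0125\cdot0.392^r$ by H\"older's inequality. Also $x^{q/2}\leq0.741^rx^2$. The Taylor series $\log\Gamma(1-w)=0.577..\,w+\frac{\pi^2}{12}w^2+\cdots$ has positive coefficients, whence
\[
\log I_q\geq-0.06r+0.2r^2\geq0.1r-0.032.
\]
Finally, $0.0125e^{0.032}<0.013$ and $0.392\cdot0.741e^{-0.1}<e^{-4/3}$.
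\end{proof}

\begin{lemma}\label{lm:phi}
Let $P(u)=\frac{u^4}{12}+\frac{u^6}{45}+\frac{u^8}{160}$. For every $t>0$,
\[
\phi(t)\geq g(t)\Big(1-\sum_jP(a_jt)\Big)-\av{f_x^1(t)}.
\]
\end{lemma}
\begin{proof}
If $\sum P(a_jt)\geq2$, use $|\phi|\leq g+\av{f_x^1}$. Otherwise $(a_jt)^2<3.1$ for all $j$, because $P(\sqrt{3.1})>2$. Consider
\[
\psi(u)=e^{u^2/2}\cos u=\sqrt e\,\E[\cosh(uZ)\cos Z]=1-\frac{u^4}{12}-\frac{u^6}{45}+\cdots.
\]
Its coefficient of $u^{2k}$ is at most $\sqrt e/(2^kk!)$ in absolute value. For $u^2\leq3.1$, the terms with $k\geq4$ thus add up to at most $\frac{\sqrt e}{384}\frac{u^8}{1-0.31}\leq\frac{u^8}{160}$. Hence $-1<1-P(a_jt)\leq\psi(a_jt)\leq1$. For numbers $\psi_j\in[-1,1]$, telescoping gives $1-\prod\psi_j\leq\sum(1-\psi_j)$. It remains to note that $\phi(t)=g(t)\prod\psi(a_jt)$.
\end{proof}

\subsection{A lemma concerning the exponential function}
The next inequality quantifies the gain from rescaling the factors in AM--GM.

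\begin{lemma}\label{lm:W}
Let $0<\kappa\leq0.3$, $0<y\leq\kappa^{-1/2}$, $u=1-y$ and $W(y)=u-y(e^u-1)e^{\kappa u/4}$. Then
\[
e^{-\kappa/4}W(y)\geq\frac5{12}\kappa u^2+\frac{\delta(y)^2}{3y}.
\]
\end{lemma}
\begin{proof}
We may assume $u\neq0$. Let $\omega=\int_0^1se^{su}\dd s=(1-ye^u)/u^2\in(0,1]$. Then
\[
\frac{W}{u^2}=\omega-(1-u\omega)\frac{e^{\kappa u/4}-1}u.
\]
Here $1-u\omega\geq0$ and $(e^{\kappa u/4}-1)/u\leq\frac\kappa4e^{\kappa/4}$. Since $e^{-\kappa/4}\geq1-\frac\kappa4$, it suffices to show that
\begin{equation}\label{eq:W}
\omega\Big(1-\frac{\kappa y}4\Big)-\frac23\kappa\geq\rho(y):=\frac{\delta(y)^2}{3yu^2}.
\end{equation}
The function $\rho$ increases on $(0,\frac14]$. On $[\frac14,4]$ it equals $\frac13(y+\sqrt y)^{-2}$, which is convex and decreasing.

\emph{Case 1: $y<1$.} We have $\omega\geq\frac12+\frac u3+\frac{u^2}8\geq\frac49+\frac u2$. So the left hand side of \eqref{eq:W} is at least $\frac49+\frac u2-\frac{3y}{40}-\frac15$. This decreasing linear function of $y$ exceeds $0.6>\rho(\frac14)=\frac{16}{27}$ at $y=\frac14$, and exceeds $0.16>\rho(1)=\frac1{12}$ at $y=1$.

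\emph{Case 2: $1<y\leq1.8$.} We have $1-\kappa y/4\geq1-\sqrt\kappa/4\geq0.86$, and $\omega\geq\frac12e^{2u/3}$ by Jensen's inequality. The left hand side of \eqref{eq:W} is thus at least $0.43e^{2u/3}-0.2$. This exceeds $0.1>\rho(1)$ on $[1,1.5]$, and $0.05>\rho(1.5)$ on $[1.5,1.8]$.

\emph{Case 3: $y\geq1.8$.} Here $y^2\omega\geq0.95$. For $y\leq2$ this follows from $\omega\geq\frac12e^{2u/3}$. For $y\geq2$ we even have $y^2\omega\geq1$, because $y^3e^{1-y}/(2y-1)$ is decreasing and less than $1$. Also $\kappa y^2\leq1$ and $y^2\rho(y)\leq16\rho(4)=\frac4{27}$. After multiplication by $y^2$, \eqref{eq:W} follows from $0.86\cdot0.95>\frac23+\frac4{27}$.
\end{proof}

\section{Integral inequalities: proofs of Theorems \ref{thm:lower} and \ref{thm:upper}}\label{sec:int}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let
\begin{equation}\label{eq:T}
T=\frac\pi2\min\Big\{\frac1{a_2},\frac3{a_1}\Big\}.
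\end{equation}
On $(0,T]$ we have $\phi_+\leq\av{f_x^0}$. Indeed, this is AM--GM for $t\leq\frac\pi{2a_1}$, while $\phi\leq0$ on the rest of the interval. For $t>T$, put $y=x/\kappa$ and $c(x)=e^{1-y}$. Since $\av{\log c}=0$, AM--GM gives
\[
|\phi|\leq\av{cf_x}\leq\av{f_x^0+cf_x^1}+\av{(c-1)_+}g.
\]
Integrating, and using $\int_T^\infty gt^{-2}\dd t\leq g(T)/T^3$, we obtain
\begin{equation}\label{eq:three}
N\geq\av H+\frac13\av{(1-c)L}-\gamma_1\frac{g(T)}{T^3}\av{(c-1)_+}.
\end{equation}
We estimate the three terms in turn. By \eqref{eq:conv} and $H(\kappa)\geq e^{-0.075}$,
\[
\av H\geq H(\kappa)+\frac v{40}.
\]

Let $\lambda=L(\kappa)e^{\kappa/4}/\kappa\geq1$. As $1-c$ has the sign of $x-\kappa$, Lemma \ref{lm:L} shows that $(1-c)L\geq\lambda(1-c)xe^{-x/4}$. Using $\av{1-y}=0$ and then Lemma \ref{lm:W}, we get
\[
\frac13\av{(1-c)L}\geq\frac{\lambda\kappa}3e^{-\kappa/4}\av{W(y)}\geq\frac5{36}v+\frac{\kappa^2d^2}9.
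\]

Since $2a_2^4\leq\kappa$ and $a_1^4\leq\kappa$, we have $T\geq\frac\pi2(2/\kappa)^{1/4}>2.5$. Hence $T^5g(T)<4.3$ and $T^{-8}<0.00675\kappa^2$, so $\gamma_1g(T)/T^3<0.0232\kappa^2$. Moreover,
\[
\av{(c-1)_+}\leq(e-1)\av{(1-y)_+}=\frac{e-1}2\av{|1-y|}\leq0.86\frac{\sqrt v}\kappa.
\]
The term subtracted in \eqref{eq:three} is therefore at most $\frac1{50}\kappa\sqrt v\leq\frac1{300}\kappa^2+\frac3{100}v$. The theorem follows, as $\frac1{40}+\frac5{36}-\frac3{100}>\frac2{15}$.
\end{proof}

For Theorem \ref{thm:upper} we need second order bounds on the $q$-th moment.

\begin{lemma}\label{lm:mq}
Let $q=4+r$, $0\leq r\leq1$, $\beta=r(2+r)$ and $\Lambda=0.0103$.

(i) If $\kappa\leq0.3$, then $m_q^4\leq1-\frac23\kappa$.

(ii) If $\kappa\leq0.3$, then
\[
m_q^q\leq1-\frac{q(q-2)}{12}\kappa+q\Big[\Big(\frac\beta{45}+\Lambda\Big)\av{x^2}+\frac3{160}\av{x^3}\Big].
\]

(iii) For $S=S_n/\sqrt n$ with $n\geq2$ and $x=1/n$,
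\[
m_q^q\geq M(x):=1-\frac{q(q-2)}{12}x+qx^2\Big[\frac\beta{45}-\frac1{96}-\Lambda-\frac x{60}-\frac{x^2}{75}\Big].
\]
\end{lemma}

Part (i) is a special case of the main result of \cite{BMNO}. It comes here as a by-product.

\begin{proof}
For $r=0$ everything follows from $m_4^4=1-\frac23\kappa$. Let $r>0$, so that the factor in front of the integral in \eqref{eq:Fq} is $q\beta/I_q$. The integrals of $t^6,t^8,t^{10},t^{12}$ against $I_q^{-1}g(t)t^{-q-1}\dd t$ are
\[
1,\qquad2-r,\qquad(2-r)(4-r),\qquad(2-r)(4-r)(6-r).
\]
After multiplication by $\beta$ they are at most $3$, $3$, $9$ and $54$. By log-concavity, $\beta\leq3e^{4(r-1)/3}$, so $0.013\beta e^{-4r/3}\leq\Lambda$. Now (ii) follows from \eqref{eq:Fq} and Lemmas \ref{lm:tail} and \ref{lm:phi}.

Since $x_j\leq0.55$ and $\beta\leq3r$, the same lemmas bound the last term in \eqref{eq:Fq} by
\[
3qr\Big(\frac1{45}+\frac{2\cdot0.55}{160}+0.013\Big)\cdot0.55\kappa\leq\frac{qr}{12}\kappa.
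\]
Thus $m_q^q\leq1-\frac q6\kappa\leq(1-\frac23\kappa)^{q/4}$, which is (i).

For (iii), the Taylor series of $\log\cos$ gives $f_x^0\leq ge^{-w}$ with $w=\frac{xt^4}{12}+\frac{x^2t^6}{45}$. Insert $\phi\leq g(1-w+\frac12w^2)+f_x^1$ into \eqref{eq:Fq} and use the bounds above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Choose an even $n$ with $\frac1{n+2}<\kappa\leq\frac1n$. Let $X$ be the random variable with values in $\{\frac1{n+2},\frac1n\}$ and mean $\kappa$, and let $V=(\frac1n-\kappa)(\kappa-\frac1{n+2})$ be its variance. Then
\begin{equation}\label{eq:X}
V\leq\frac{10}{27}\kappa^3\leq\frac{\kappa^2}9,\qquad\E X^3\leq\frac38\E X^2,\qquad\E X^4\leq\frac5{32}\E X^2.
\end{equation}
Indeed, for $n\geq4$ we have $V\leq\frac{\kappa^2}{n(n+2)}\leq\frac{\kappa^3}4$ and $X\leq\frac14$. For $n=2$, the ratios $V/\kappa^3$, $\E X^3/\E X^2$ and $\E X^4/\E X^2$ increase with $\kappa\in[0.25,0.3]$, and equalities hold at $\kappa=0.3$.

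From $y(1-y)^2\geq\frac9{16}\delta(y)^2$ we get $v\geq\frac9{16}\kappa^3d^2\geq\frac{27}{64}\kappa^3\geq V$. Next,
\[
\av{x^3}=\kappa^3+\av{(x-\kappa)^2(x+2\kappa)}\leq0.3\kappa^2+1.15v,
\]
and \eqref{eq:X} gives
\[
\E\Big[X^2\Big(\frac1{96}+\Lambda+\frac X{60}+\frac{X^2}{75}\Big)\Big]\leq\frac{10}9\Big(\frac1{96}+\Lambda+\frac1{160}+\frac1{480}\Big)\kappa^2\leq0.0323\kappa^2.
\]
By Lemma \ref{lm:mq}(ii), therefore,
\begin{align*}
\frac{m_q^q-\E M(X)}q&\leq\frac{v-V}{15}+\Lambda(\kappa^2+v)+\frac3{160}(0.3\kappa^2+1.15v)+0.0323\kappa^2\\
&\leq0.0986v+0.0483\kappa^2-\frac V{15}.
\end{align*}
Note that the last expression is nonnegative.

The values of $1/X$ are even integers. So $M(X)\leq K^qH(X)^q$ by Lemma \ref{lm:mq}(iii), \eqref{eq:flat} and the definition of $K$. Lemma \ref{lm:H} gives
\[
(H^q)''=qH^q(\ell''+q\ell'^2)\leq qe^{-5x/6}\Big(\frac x4+\frac5{16}\Big)\leq\frac{5q}{16},
\]
and hence $\E H(X)^q\leq H(\kappa)^q+\frac{5q}{32}V$. Using $K\geq1$ and $(\frac5{32}-\frac1{15})V\leq0.01\kappa^2$, we arrive at
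\[
(m_q/K)^q\leq H(\kappa)^q+q(0.0986v+0.0583\kappa^2).
\]
Let $s=\frac2{15}v+\frac2{25}\kappa^2$. Since $H(\kappa)^{q-1}\geq e^{-\kappa}>0.74$, the right hand side is at most $H(\kappa)^q+qH(\kappa)^{q-1}s\leq(H(\kappa)+s)^q$.
\end{proof}

\section{Local argument}\label{sec:local}

Here and in the next section, $Z$ is independent of the signs, and $U$ is uniform on $[-1,1]$ and independent of everything else. We use Gaussian integration by parts together with its analogue for signs,
\begin{equation}\label{eq:parts}
\E[\e_1F(b\e_1)]=b\,\E F'(bU).
\end{equation}

\begin{lemma}\label{lm:add}
For $4\leq q\leq5$, $n\geq2$ and $w\geq0$, we have
\[
\|S_n+\sqrt wZ\|_q^2\leq\Big(1+\frac w{n-1}\Big)\|S_n\|_q^2.
\]
\end{lemma}
\begin{proof}
Let $s=q-2\in[2,3]$, $Y=S_{n-1}+\sqrt wZ$, $h(y)=\E|Y+y|^s$ and $F(w)=\E|S_n+\sqrt wZ|^q$. Integration by parts gives
\[
F'=\frac{q(q-1)}2h(1),\qquad F=(q-1)\Big(n\int_0^1h+wh(1)\Big),
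\]
as well as
\[
sh(1)=nh'(1)+s(s-1)w\,\E|Y+1|^{s-2}\geq nh'(1).
\]
For real $A<B$,
\[
|B|^{s-1}\sgn B-|A|^{s-1}\sgn A\leq(B-A)(|A|^{s-2}+|B|^{s-2}).
\]
This is clear if $A\leq0\leq B$, and reduces to $AB^{s-2}\leq BA^{s-2}$ if $0<A<B$; the remaining case is symmetric. Taking $A=Y-y$ and $B=Y+y$ yields $\frac{s-1}2h'(y)\leq yh''(y)$. So $h'(y)\leq y^{(s-1)/2}h'(1)$ on $(0,1]$, and
\[
h(1)-\int_0^1h=\int_0^1yh'(y)\dd y\leq\frac2{s+3}h'(1)\leq\frac{h(1)}n.
\]
Consequently $(\log F)'\leq\frac q{2(n-1+w)}$, and we integrate in $w$.
\end{proof}

Given $n\geq1$, define
\[
b=\frac1n\sum_{j\leq n}a_j,\qquad\Delta^2=\sum_{j\leq n}(a_j-b)^2,\qquad\sigma^2=\sum_{j>n}a_j^2.
\]
Let $\theta$ be the angle between $a$ and the vector $\mathbf 1_n=(1,\dots,1,0,\dots)$ with $n$ ones. Then $nb^2=\cos^2\theta$ and $\Delta^2+\sigma^2=\sin^2\theta$.

The proof of the next lemma uses a crude Khinchin inequality for signs conditioned to sum to zero. A sharp inequality of this kind is given in \cite{IX}.

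\begin{lemma}\label{lm:near}
For every $n$, we have $\|S\|_1\geq b\|S_n\|_1$. If $n$ is even, then
\begin{equation}\label{eq:cone}
\|S\|_1\geq\Big(b+\frac Rn\Big)\|S_n\|_1,\qquad R=\Big(\frac{n^2\Delta^2}{4(n-1)^2}+\frac{\sigma^2}2\Big)^{1/2}.
\end{equation}
Suppose in addition that either $n\geq4$ and $n\tan^2\theta\leq1$, or $n=2$ and $\tan^2\theta\leq\frac14$. Then $\|S\|_q/\|S\|_1\leq\|S_n\|_q/\|S_n\|_1$ for $4\leq q\leq5$.
\end{lemma}
\begin{proof}
We have $\E|S|\geq\E[S\sgn S_n]+\E[|S|;S_n=0]$, and the first term equals $b\,\E|S_n|$.

Let $n$ be even. The law of $(\e_1,\dots,\e_n)$ given $S_n=0$ is obtained by drawing a uniform perfect matching of $\{1,\dots,n\}$ and giving the two members of each pair opposite signs, independently for different pairs. Let $Q$ be the sum of $(a_i-a_j)^2$ over the matched pairs. Then $Q\leq2\Delta^2$ and $\E Q=\frac n{n-1}\Delta^2$, so $\E\sqrt Q\geq\frac{n\Delta}{\sqrt2(n-1)}$. Szarek's inequality for a fixed matching, followed by Jensen's inequality, gives
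\[
\E\big[|S|\,\big|\,S_n=0\big]\geq\E\sqrt{\frac{Q+\sigma^2}2}\geq\sqrt{\frac{(\E\sqrt Q)^2+\sigma^2}2}\geq R.
\]
As $\mathbb P(S_n=0)=\E|S_n|/n$, this proves \eqref{eq:cone}.

By \eqref{eq:eaton}, $\|S\|_q$ does not decrease if we equalise the squares of the first $n$ coefficients and split the others into many small ones. The central limit theorem and Lemma \ref{lm:add} then give
\[
\|S\|_q^2\leq\Big\|\sqrt{b^2+\Delta^2/n}\,S_n+\sigma Z\Big\|_q^2\leq\Big(b^2+\frac{\Delta^2}n+\frac{\sigma^2}{n-1}\Big)\|S_n\|_q^2.
\]
In view of \eqref{eq:cone}, it is enough to check that $\Delta^2+\frac n{n-1}\sigma^2\leq2bR$. Note that $2R\geq(\Delta^2+2\sigma^2)^{1/2}$. By the Cauchy--Schwarz inequality, $\Delta^2+\frac n{n-1}\sigma^2$ is thus at most $2R\sin\theta$ for $n\geq4$, and at most $2\sqrt2R\sin\theta$ for $n=2$. Our assumptions say that $\sin\theta\leq b$ in the first case and $\sqrt2\sin\theta\leq b$ in the second.
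\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
In each case we either apply the last part of Lemma \ref{lm:near}, or show that $m_q\leq m_1$.

\emph{Case (i): $\kappa\leq0.3$ and $d^2\leq\frac34$.} Let $z=a/\sqrt\kappa$, and let $n$ be the number of $j$ with $z_j>\frac12$. Since $d<1$, we have $|z-\mathbf1_n|=d$, and $n\geq1$ because $|z|>1$. Hence
\[
\sin^2\theta\leq d^2\min\{\kappa,1/n\}.
\]
In particular $\cos^2\theta\geq0.775$. From $0.3\geq\kappa\geq\cos^4\theta/n>0.6/n$ we get $n\geq3$.

If $n$ is even, then $\sin^2\theta\leq\frac3{4n}\leq\frac1{n+1}$, and Lemma \ref{lm:near} applies. If $n$ is odd, observe that
\[
2\sum_{j\leq n}z_j=\frac1\kappa+n-d^2\geq\Big(\frac1\kappa-\frac13\Big)+\Big(n-\frac5{12}\Big).
\]
By AM--GM, $\cos^2\theta\geq(1-\frac\kappa3)(1-\frac5{12n})$. Lemma \ref{lm:H} gives $H(x)^{-2}\geq e^{x/2-x^3/12}\geq1+\frac x2$. Therefore, by Lemma \ref{lm:near}, \eqref{eq:flat} and Lemma \ref{lm:mq}(i),
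\[
m_1^2\geq\Big(1+\frac1{2n}\Big)\Big(1-\frac5{12n}\Big)\Big(1-\frac\kappa3\Big)\geq1-\frac\kappa3\geq m_q^2.
\]

From now on $\kappa>0.3$. Move $(x_j)$ along a segment towards a long vector with equal entries until $\kappa=0.3$. By \eqref{eq:eaton} and Lemma \ref{lm:mq}(i), $m_q\leq0.8^{1/4}<0.9458$, so $\gamma_1m_q<0.7548$. Since $\E|S|\geq a_1$, we may assume that $a_1<0.755$. Put $\alpha=a_1+a_2$.

\emph{Case (ii): $\alpha>\frac43$.} With $n=2$ we have $\tan^2\theta<\frac18$, and Lemma \ref{lm:near} applies.

\emph{Case (iii): $1.02\leq\alpha\leq\frac43$.} Inequality \eqref{eq:cone} with $n=2$ gives
\[
\E|S|\geq\frac12\Big(\alpha+\sqrt{\tfrac12-\tfrac14\alpha^2}\Big).
\]
This concave function of $\alpha$ exceeds $0.7548$ at both ends of the interval.

\emph{Case (iv): $\alpha<1.02$.} We have $a_1^2\geq\kappa$, so $a_1>0.5$. Also
\[
0.3<\kappa\leq a_1^4+(1.02-a_1)^2(1-a_1^2)=1.0404-2.04a_1-0.0404a_1^2+2.04a_1^3.
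\]
This polynomial is convex on $[0.5,0.7]$ and less than $0.3$ at both ends. Hence $a_1>0.7$ and $a_2<0.32$. Let $\sigma=(1-a_1^2)^{1/2}>0.655$. Then $a_2/\sigma<0.45$, because $(1.02-a_1)/\sigma$ decreases in $a_1$ on $[0.7,0.755]$.

The number $T$ from \eqref{eq:T} satisfies $T>4.9$, so $\sigma T>3.2$. As before, $\phi\leq g$ on $(0,T]$. For $t>T$ we drop the first factor of $\phi$ and use $|\phi(t)|\leq\sum_{j\geq2}\xi_jf_{\xi_j}(\sigma t)$, where $\xi_j=x_j/\sigma^2$. By \eqref{eq:Fp} and Lemma \ref{lm:L},
\[
1-m_1\leq\frac{\sigma\xi_2}3\Big(1+\frac{\xi_2}3\Big)+\frac{g(\sigma T)}{(\sigma T)^3}\leq\frac{0.32\cdot0.45}3\cdot1.0675+0.0002<0.052.
\]
Thus $m_1>0.948>m_q$.
\end{proof}

\section{Gaussian constants: Proof of Theorem \ref{thm:gauss}}\label{sec:gauss}

Put
\[
\eta=\frac\kappa4+\frac{\kappa^2}{24}-\frac v{12},
\]
and note that $\frac\kappa5\leq\eta\leq\frac7{24}$. We shall prove that $m_q\leq e^{-\eta}\leq m_p$. Together with \eqref{eq:two}, this gives the theorem.

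\begin{lemma}\label{lm:large-q}
For $q\geq5$, we have $m_q\leq e^{-\eta}$.
\end{lemma}
\begin{proof}
For $0<w<1$, let $X=\sqrt wS+\sqrt{1-w}Z$, $F(w)=\E|X|^q$ and $A=\E|X|^{q-2}$. For each $j$ with $a_j>0$, let
\[
b_j=\sqrt wa_j,\qquad h_j(y)=\E|X-b_j\e_j+y|^{q-2},\qquad\E h_j(b_jU)=(1-D_j)A,
\]
the last equation being the definition of $D_j$. Note that $h_j(b_j)=A$. With $D=\sum x_jD_j$, integration by parts gives $F=(q-1)(1-wD)A$ and $F'=-\frac{q(q-1)}2DA$. Hence
\begin{equation}\label{eq:D}
\log m_q=-\frac12\int_0^1\frac D{1-wD}\dd w.
\end{equation}

Fix $j$ and write $b=b_j$, $h=h_j$, $Y=X-b\e_j$ and $\Psi(s)=|s|^{q-2}$. Since $q\geq5$, the function $\Psi''$ is convex, so its expectation does not decrease when $U$ is replaced by a random sign. By \eqref{eq:parts},
\[
3h(y)\leq(q-2)h(y)=\E[(Y+y)\Psi'(Y+y)]\leq yh'(y)+(1-b^2)h''(y).
\]
Multiply by $b^2-y^2$ and integrate by parts over $[0,b]$ to get
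\[
2b^3A\leq\int_0^b(2+2b^2-2y^2)\,yh'(y)\dd y\leq(2+b^2)\int_0^byh'(y)\dd y=(2+b^2)bD_jA.
\]
The second step is Chebyshev's inequality for the measure $y\dd y$, which applies because $h'$ is increasing. Thus $D_j\geq wx_j/(1+wx_j/2)$.

Let $\tau=\av{x^2}=\kappa^2+v$. Jensen's inequality with weights $x_j^2/\kappa$ gives $D\geq w\kappa/(1+\frac{w\tau}{2\kappa})$. We substitute this into \eqref{eq:D} and use $\frac1{1+s}\geq1-s$ for $s>-1$:
\[
-\log m_q\geq\frac12\int_0^1w\kappa\Big(1-\frac{w\tau}{2\kappa}+w^2\kappa\Big)\dd w=\frac\kappa4-\frac\tau{12}+\frac{\kappa^2}8=\eta.\qedhere
\]
\end{proof}

\begin{lemma}\label{lm:Neta}
We have $N\geq e^{-\eta}$.
\end{lemma}
\begin{proof}
If $v\leq\kappa^2/2$, then $N\geq\av H\geq e^{-\kappa/4}\geq e^{-\eta}$. Suppose that $v>\kappa^2/2$. Since $v\leq\kappa^{3/2}-\kappa^2$, this forces $\kappa<\frac49$ and $v<\frac19$. If $\kappa\leq0.3$, Theorem \ref{thm:lower} gives
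\[
N\geq e^{-\kappa/4}+\Big(\frac2{15}-\frac1{150}\Big)v\geq e^{-\kappa/4}\Big(1+\frac v8\Big)\geq e^{-\kappa/4+v/12}\geq e^{-\eta}.
\]
If $0.3<\kappa<\frac49$, Lemma \ref{lm:H} gives $\ell(\kappa)+\frac\kappa4\geq\ell(0.3)+0.075\geq0.001$, and then \eqref{eq:conv} gives
\[
\log N\geq-\frac\kappa4+0.001+\frac v{41}.
\]
This is at least $-\eta$ provided that $v\leq0.7\kappa^2+0.016$. The latter holds because $1.7\kappa^2+0.016-\kappa^{3/2}$ is positive at $\kappa=0.3$ and increasing afterwards.
\end{proof}

It remains to pass from the first moment to the $p$-th. As $m_2=1$, we may assume that $1\leq p<2$. Let now $T=\pi/(2a_1)\geq\pi/2$. Since $\phi_+\leq g$ on $(0,T]$, the function $(g-\phi_+)((t/T)^{1-p}-1)$ is nonnegative there. For $t>T$ it is at least $-(p-1)g(t)(t-T)/T$. Using $\int_T^\infty(t-T)g\dd t\leq g(T)/T^2$, we obtain
\[
T^{p-1}\int_0^\infty\frac{g-\phi_+}{t^{p+1}}\dd t\geq J_1(N-1)-(p-1)\frac{g(T)}{T^5}\geq-J_1\Big(1-e^{-\eta}+(p-1)\frac\kappa{40}\Big).
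\]
In the last step we used Lemma \ref{lm:Neta} and $\gamma_1g(T)/T^5\leq\gamma_1g(\frac\pi2)(\frac2\pi)^5a_1^4\leq\frac\kappa{40}$.

The function $\log J_p$ is convex, and its derivative at $p=1$ is $-0.364..>-\log\frac\pi2$. So $T^{p-1}J_p\geq J_1$, and \eqref{eq:Fp} yields
\[
m_p^p\geq e^{-\eta}-(p-1)\frac\kappa{40}\geq e^{-p\eta},
\]
because $e^{-\eta}-e^{-p\eta}\geq(p-1)\eta e^{-2\eta}\geq(p-1)\frac\kappa{10}$. This proves Theorem \ref{thm:gauss}.\hfill$\square$

\medskip

We close with the cases left open. For $0<p<1$ and $q\geq4$, the Gaussian constant is never the best one. To see this, take $S_n/\sqrt n$ with $n$ even and $x=1/n$. In \eqref{eq:Fp}, the function $g-f_x^0$ contributes $O(1/n)$, whereas $f_x^1$ subtracts a quantity of order $n^{-(p+1)/2}$. On the other hand, $m_q=1-O(1/n)$ by Lindeberg's replacement argument, so $m_q>m_p$ for large $n$. We have not determined $C_{p,q}$ for $p<1$, $q>4$, nor for $1<p<p_0$, $2<q<5$. It is natural to ask whether the analogue of \eqref{eq:main} holds in these ranges too.

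\end{document}
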